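# Exponentially long-lived superflow in the hard-core lattice Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard-core Bose gas at half filling on a torus of side $L$, set in motion with a fixed number of circulation quanta and then left to its Schrödinger evolution. The particle current does not commute with the Hamiltonian. We prove that the circulation nevertheless survives for a time $\exp(cL^{d-1})$ at zero temperature in dimensions $d=2,3$. At low positive temperature in $d=3$ it survives for a time $\exp(AL)$, for every $A$. For diagonal flow in $d=3$, a fixed fraction of the initial current persists for the same times. This derives persistent currents from the microscopic dynamics of a strongly interacting gas at fixed density. The proof combines geometric exponential tilting with an infrared bound that holds for arbitrary states.

---

A superfluid that is set in motion around a ring keeps flowing. Such persistent currents are observed in liquid helium [1] and in ultracold gases [2], and they are one of the two defining phenomena of superfluidity [3]. By Bloch's theorem they are not an equilibrium effect [4]. The accepted explanation is topological: the phase of the condensate winds around the ring, and the flow decays only when a vortex crosses the sample. For a fixed winding number on a $d$-dimensional torus of side $L$, nucleation theory [5,6] suggests the lifetimes
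$$
\exp(cL^{d-1})\ \text{ at zero temperature},\qquad \exp(cL^{d-2})\ \text{ at positive temperature},\tag{1}
$$
up to logarithms in the exponents. This picture takes a classical condensate field for granted. Deriving it from the many-body Schrödinger equation is a long-standing problem.

Rigorous work has concentrated on static properties. Bose–Einstein condensation of the half-filled hard-core lattice gas was proved by Dyson, Lieb and Simon [7] and by Kennedy, Lieb and Shastry [8]; see [9] for recent progress in the continuum. The equilibrium response to slow rotation is known in the Gross–Pitaevskii limit [10], and the phonon spectrum in the mean-field limit [11]. Landau-type stability criteria are studied in [12,13]. Topological protection of currents has been proved for classical models, namely the Ginzburg–Landau functional [14] and a rotor chain at vanishing temperature [15]. We know of no earlier proof that superflow is long-lived in a nonintegrable quantum gas with short-range interactions at fixed density.

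In this Letter, we prove that the times (1) are lower bounds on the lifetime of superflow in the hard-core lattice gas. The exponential factors come from the *geometric exponential tilting* method of Faupin, Lemm, Sigal and Zhang [16]. They showed that supersonic motion of a macroscopic cluster of particles is suppressed at a rate that grows with the system size. We use their method to suppress a different macroscopic event, the unwinding of the condensate. Their distance between two regions of the lattice is replaced by the distance between two homotopy classes of condensate fields.

*Example: classical condensate.* The geometry is easiest to see for a classical field $m$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Write $\|m\|$ for its $L^2$ norm and fix $0<m_0<1$. Set
$$
\mathcal I(m)=\tfrac12\|\nabla m\|^2\quad\text{if } m\in H^1(\mathbb T^d;\mathbb C),\ \ \|m\|\le1,\ \ |m|\ge m_0 \text{ a.e.},\tag{2}
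$$
and $\mathcal I(m)=\infty$ otherwise. A field of finite energy has a winding vector
$$
\deg m=\frac1{2\pi i}\int_{\mathbb T^d}\bar u\,\nabla u\ \in\mathbb Z^d,\qquad u=m/|m| .
$$
For an energy level $R>0$, define
$$
\mathcal M_w=\{m:\ \mathcal I(m)\le R,\ \deg m=w\},\qquad \delta=\frac{m_0^2}{5\sqrt R}.\tag{3}
$$
Different sets $\mathcal M_w$ are at $L^2$ distance at least $10\delta$ (Supplemental Material, Part I). A classical field that moves continuously with energy at most $R$ therefore never unwinds. For the quantum gas, we must derive the constraint $|m|\ge m_0$, and we must control tunneling between the sets $\mathcal M_w$.

*Setup and main results.* Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even. We represent hard-core bosons by spin-$\frac12$ operators, $a_x=S^1_x+iS^2_x$ and $n_x=a_x^\dagger a_x$, and we write $\mathbf S_x=(S_x^1,S_x^2)$.

*The model.* The Hamiltonian and the total current in direction $j$ are
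$$
H=-\frac12\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)=-\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y,\qquad
J_j=\frac1{2i}\sum_x\big(a_x^\dagger a_{x+e_j}-a_{x+e_j}^\dagger a_x\big).
$$
Let $\omega\propto e^{-H/\tau}$ be the Gibbs state at temperature $\tau$. For $\tau=0$ it is the normalized ground-state projection. We work in two regimes:

(i) $d\in\{2,3\}$ and $\tau=0$;

(ii) $d=3$ and $0<\tau\le\tau_0$, where $\tau_0>0$ is an absolute constant.

For $w\in\mathbb Z^d$, the boost $B_w=\exp\big(\frac{2\pi i}{L}\sum_x (w\cdot x)\,n_x\big)$ gives every particle the momentum $2\pi w/L$. We study the flowing state
$$
\rho_0=B_w\,\omega\,B_w^\dagger,\qquad \rho_t=e^{-itH}\rho_0\,e^{itH}.\tag{4}
$$

*The main results.* Our first result concerns the current.

**Theorem 1 (Persistent current).** *Let $d=3$, $0\le\tau\le\tau_0$, $w=(n,n,n)$ with $n\ge1$, and $J=J_1+J_2+J_3$. There is $c=c(n)>0$ such that, for every $A>0$ and all sufficiently large $L$,*
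$$
\operatorname{Tr}\rho_tJ\ \ge\ \tfrac1{50}\operatorname{Tr}\rho_0J\ >0\qquad\text{for all}\quad |t|\le\begin{cases}e^{cL^2},&\tau=0,\\ e^{AL},&\tau>0.\end{cases}\tag{5}
$$

Theorem 1 rests on an approximate conservation law, which we now formulate. The two components of the condensate field do not commute, so we read them off from different sublattices. Let $|s\rangle$, $s\in\{\pm\frac12\}^\Lambda$, be the joint eigenbasis of $S^1_x$ on the even sites and $S^2_x$ on the odd sites. Put $\zeta_x=2s_x$ on even sites and $\zeta_x=2is_x$ on odd sites. For an integer $K<L/2$, the coarse-grained condensate field is
$$
M(s)(\xi)=\sum_{q\in\mathbb Z^d,\ |q|_\infty\le K}\ L^{-d}\sum_{x\in\Lambda}\zeta_x\,e^{2\pi iq\cdot(\xi-x/L)},\qquad\xi\in\mathbb T^d .\tag{6}
$$
It satisfies $\|M(s)\|\le1$. We regard functions of $M$ as operators that are diagonal in the basis $|s\rangle$.

Let $E_0$ be the ground-state energy and $\alpha_0=-\lim_{L\to\infty}E_0/(dL^d)$. A product trial state gives $\alpha_0\ge\frac14$. In (2) and (3) we take
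$$
m_0^2=0.07\,\alpha_0\quad(d=2),\qquad m_0^2=0.515\,\alpha_0\quad(d=3).
$$
The gas *has circulation $w$* if $M$ is close to a field of winding $w$. The corresponding projections
$$
P_w=\mathbf 1\big(\operatorname{dist}(M,\mathcal M_w)\le3\delta\big)
$$
are mutually orthogonal. We write $P=\sum_wP_w$ and $P_w(t)=e^{itH}P_we^{-itH}$.

**Theorem 2 (Conservation of circulation).** *Let $R\ge10$. For every sufficiently large $K$ there is $c>0$ such that the following hold for all sufficiently large $L$.*

*(a) In regime (i), let $\Pi=\mathbf 1\big(H\le E_0+(R-3)L^{d-2}\big)$. For all $w$ and $t$,*
$$
\|(1-P)\Pi\|\le e^{-2cL^{d-1}},\qquad\|(P_w(t)-P_w)\Pi\|\le|t|\,e^{-2cL^{d-1}}.
$$

*(b) In regime (ii), for all $w$ and $t$,*
$$
\operatorname{Tr}\omega(1-P)\le e^{-(R-2)L/\tau},\qquad\operatorname{Tr}\omega\,(P_w(t)-P_w)^2\le t^2e^{-(R-2)L/\tau}.
$$

*(c) Fix $w\in\mathbb Z^d$ and $\varepsilon>0$ in advance, and take $R$ sufficiently large. Then the state (4) satisfies $\operatorname{Tr}\rho_tP_w\ge1-\varepsilon$ for all $|t|\le t_L$, where $t_L=e^{cL^{d-1}}$ in regime (i) and $t_L=e^{RL/(8\tau)}$ in regime (ii).*

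Both theorems are proved in the Supplemental Material. In words, the gas has a well-defined integer circulation at the energy scale of superflow, and this integer is constant for exponentially long times.

We add three comments. First, part (a) is an operator norm bound, so it covers every way of preparing the flow with energy $O(L^{d-2})$. It also survives impurities of total strength $O(L^{d-2})$; see the remark after the proof.

Second, momentum conservation does not explain the result. With $L^d/2$ particles, $B_w$ shifts the total momentum by a reciprocal lattice vector.

Third, the results have limits. We bound the current itself only for diagonal flow in $d=3$; in the other cases we prove that the circulation persists. The fraction $1/50$ is not optimal, and the constant $c$ is not explicit. We prove no upper bound on the lifetime.

*Description of the proof method.* There are two tasks. The first is to find an energy barrier between the winding sectors. Its height is of order $L^{d-2}$, far below the extensive zero-point energy, so it is invisible to estimates on the energy density. We show that the excess free energy of *every* state is bounded below by the classical functional (2), suitably regularized and evaluated on $M$. The main ingredient is an extension of the infrared bound of [7,8] from equilibrium to arbitrary states. We obtain it by measuring the field weakly and applying Gaussian domination to the states after the measurement.

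The second task is to bound tunneling through the barrier. Let $r$ be the distance from $M$ to $\bigcup_w\mathcal M_w$, and let $T=e^{\mu r}$. Following [16], we insert $T^{-1}T$ on both sides of a propagator:
$$
\|\mathbf 1_{r\ge2\delta}\,e^{-\sigma H'}\,\mathbf 1_{r<\delta}\|\le\|\mathbf 1_{r\ge2\delta}T^{-1}\|\;\|Te^{-\sigma H'}T^{-1}\|\;\|T\mathbf 1_{r<\delta}\|.\tag{7}
$$
Here $H'$ is the Hamiltonian with the wells filled in. The outer factors give $e^{-\mu\delta}$. In real time, the middle factor is governed by a hyperbolic sine and yields a light cone [16]. In imaginary time it is governed by a hyperbolic cosine, so the tilt costs only the second-order energy $\mu^2L^{-d}$. The barrier pays this cost up to $\mu\sim L^{d-1}$, which is the first exponent in (1).

Exponential weights of this kind go back to Combes and Thomas [17]. The passage from a barrier to an almost conserved projection is a bottleneck argument, as used for codes in [18,19].

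*Conclusions.* We have shown that superflow in the hard-core lattice Bose gas is metastable under the exact unitary dynamics, with lifetimes at least of the order (1). The tilting step needs only a short-range Hamiltonian, while the barrier relies on reflection positivity. A barrier estimate away from half filling, or in the continuum, is the main missing ingredient for those systems. Matching upper bounds on the lifetime also remain open.

**Data availability.** This work involves no data.

**References**

[1] J. D. Reppy and D. Depatie, Phys. Rev. Lett. **12**, 187 (1964).
[2] C. Ryu et al., Phys. Rev. Lett. **99**, 260401 (2007).
[3] A. J. Leggett, Rev. Mod. Phys. **71**, S318 (1999).
[4] H. Watanabe, J. Stat. Phys. **177**, 717 (2019).
[5] J. S. Langer and M. E. Fisher, Phys. Rev. Lett. **19**, 560 (1967).
[6] G. E. Volovik, JETP Lett. **15**, 81 (1972).
[7] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978).
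[8] T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).
[9] OpenAI, *A density-uniform condensate bound for dilute Bose gases*, preprint (2026), github.com/openai/math.
[10] E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. B **66**, 134529 (2002).
[11] R. Seiringer, Commun. Math. Phys. **306**, 565 (2011).
[12] H. D. Cornean, J. Dereziński, and P. Ziń, J. Math. Phys. **50**, 062103 (2009).
[13] G. L. Sewell and W. F. Wreszinski, J. Phys. A **42**, 015207 (2009).
[14] J. Rubinstein and P. Sternberg, Commun. Math. Phys. **179**, 257 (1996).
[15] C. Cosco and A. Shapira, J. Math. Phys. **62**, 043301 (2021).
[16] J. Faupin, M. Lemm, I. M. Sigal, and J. Zhang, *Macroscopic suppression of supersonic quantum transport*, arXiv preprint (2025).
[17] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
[18] C. Yin, R. Nandkishore, and A. Lucas, Phys. Rev. Lett. **133**, 137101 (2024).
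[19] T. Rakovszky, B. Placke, N. P. Breuckmann, and V. Khemani, arXiv:2412.09598.
[20] H. J. Groenewold, Int. J. Theor. Phys. **4**, 327 (1971).
[21] J. E. Björnberg and D. Ueltschi, *Reflection positivity and infrared bounds for quantum spin systems*, arXiv:2204.12896.
[22] P. W. Anderson, Phys. Rev. **83**, 1260 (1951).
[23] R. Bhatia, *Matrix Analysis* (Springer, 1997).

---

# Supplemental Material

Part I proves the facts about classical fields stated in the example. Part II proves Theorems 1 and 2.

Throughout, $C$ denotes constants that depend only on $d$, unless a subscript indicates more. We write $\chi_v(\xi)=e^{2\pi iv\cdot\xi}$, $y_+=\max(y,0)$, and $\operatorname{Re}A=\frac12(A+A^\dagger)$.

## I. Winding sectors of classical fields

The following is a quantitative form of a known fact; compare [14].

**Lemma 3.** *Let $\mathcal I(m)<\infty$ and $v\in\mathbb Z^d$.*

*(a) $\deg m\in\mathbb Z^d$ and $\mathcal I(m)\ge2\pi^2m_0^2|\deg m|^2$.*

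*(b) $\deg(\chi_vm)=\deg m+v$ and $\mathcal I(\chi_vm)\le2\mathcal I(m)+4\pi^2|v|^2$.*

*(c) If $m\in\mathcal M_w$, $m'\in\mathcal M_{w'}$ and $w\ne w'$, then $\|m-m'\|\ge10\delta$.*

*Proof.* The map $\zeta\mapsto\zeta/\max(|\zeta|,m_0)$ is $m_0^{-1}$-Lipschitz. Hence $u=m/|m|$ lies in $H^1$, with $|\nabla u|\le|\nabla m|/m_0$.

The field $V=-i\bar u\nabla u$ is real, and $\nabla u=iVu$. It is curl-free in the sense of distributions, because
$$
\partial_j(\bar u\,\partial_lu)-\partial_l(\bar u\,\partial_ju)=\partial_j\bar u\,\partial_lu-\partial_l\bar u\,\partial_ju=V_jV_l-V_lV_j=0 .
$$
Thus $V=2\pi\deg m+\nabla\varphi$ with a real $\varphi\in H^1(\mathbb T^d)$. The function $\tilde u=ue^{-i\varphi}$ has modulus one and satisfies $\nabla\tilde u=2\pi i(\deg m)\tilde u$. Its Fourier series shows that $\deg m\in\mathbb Z^d$. Since $\|V\|\ge2\pi|\deg m|$, we obtain (a).

Part (b) follows from the product rule and $\|m\|\le1$.

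For (c), let $u'=m'/|m'|$ and choose $j$ with $w_j\ne w_j'$. Integration by parts gives
$$
2\pi\le\Big|\int(\bar u-\bar u')\,\partial_ju-\int(u-u')\,\partial_j\bar u'\Big|\le\frac{2\sqrt{2R}}{m_0^2}\,\|m-m'\| .
$$
Since $\pi/\sqrt2>2$, the claim follows. ∎

## II. Proof of Theorems 1 and 2

The proof has five steps.

- In Step 1, we prove an infrared bound for arbitrary states.
- In Step 2, we show that states of small excess free energy are ordered in every macroscopic cube.
- In Step 3, we bound the excess free energy below by the classical functional $\mathcal I$.
- In Step 4, we use exponential tilting to bound the weight of the barrier region.
- In Step 5, we deduce the theorems.

We always work in regime (i) or (ii). Let $\mathcal S$ be the von Neumann entropy. For a state $\rho$, set
$$
\mathcal F(\rho)=\operatorname{Tr}\rho H-\tau\mathcal S(\rho),\qquad F_0=\min\mathcal F=\mathcal F(\omega),\qquad X(\rho)=L^{2-d}\big(\mathcal F(\rho)-F_0\big).
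$$
Momenta $k$ range over $\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$, and $\hat f_k=L^{-d/2}\sum_xe^{-ik\cdot x}f_x$. We put
$$
\gamma_k=\frac1d\sum_{j}\cos k_j,\qquad\epsilon_k=2d(1-\gamma_k)\ge\frac4{\pi^2}|k|^2 .
$$
Integrals over $k$ use the normalized measure on $(-\pi,\pi]^d$.

### Step 1: An infrared bound for arbitrary states

We use Gaussian domination [7, Theorem 4.2]: *for every $\beta>0$, the function*
$$
h\mapsto\operatorname{Tr}\exp\Big(-\frac\beta2\sum_{\langle xy\rangle}|\mathbf S_x-\mathbf S_y-h_x+h_y|^2\Big),\qquad h:\Lambda\to\mathbb R^2,
$$
*is maximal at $h=0$.* It applies because $S^1$ and $S^2$ are simultaneously real in a suitable basis; see also [8].

Note that $\frac12\sum_{\langle xy\rangle}|\mathbf S_x-\mathbf S_y|^2$ equals $H$ plus a constant. The Gibbs variational principle with $h_x=\langle\mathbf S_x\rangle_\rho$ therefore gives, for every state $\rho$,
$$
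\mathcal F(\rho)-F_0\ \ge\ \frac12\sum_{\langle xy\rangle}\big|\langle a_x\rangle_\rho-\langle a_y\rangle_\rho\big|^2.\tag{S1}
$$
The case $\tau=0$ follows by taking the limit.

Inequality (S1) sees only the mean of the field. A measurement turns fluctuations into conditional means, and the next lemma records what this costs. The entropy difference in (c) is Groenewold's information gain [20].

**Lemma 4.** *Let $\{|s\rangle\}$ be any orthonormal basis, and let $f$ map its labels to $\mathbb R^N$. Given a state $\rho$, draw $s$ with probability $\rho_{ss}$. Let $Y$ be $f(s)$ plus an independent standard Gaussian vector. Define*
$$
A_y=(2\pi)^{-N/4}\sum_se^{-|y-f(s)|^2/4}|s\rangle\langle s|,\qquad\rho^y=\frac{A_y\rho A_y}{\operatorname{Tr}A_y\rho A_y}.
$$

*(a) The diagonal of $\rho^y$ is the conditional law of $s$ given $Y=y$.*

*(b) $\mathbb E\,\rho^Y_{ss'}=e^{-|f(s)-f(s')|^2/8}\rho_{ss'}$.*

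*(c) $\mathcal S(\rho)-\mathbb E\,\mathcal S(\rho^Y)\le\frac12\mathbb E|f(s)|^2$.*

*Proof.* The density of $Y$ is $p(y)=\operatorname{Tr}A_y\rho A_y$. Part (a) is Bayes' rule, and part (b) is a Gaussian integral.

For (c), let $\mathcal C$ be the channel that sends the label $s$ to the state $\rho^{1/2}|s\rangle\langle s|\rho^{1/2}/\rho_{ss}$. It maps the law $\mathbb P$ of $s$ to $\rho$. It maps the conditional law $\mathbb P_y$ to $\rho^{1/2}A_y^2\rho^{1/2}/p(y)$, which has the same spectrum as $\rho^y$. By monotonicity of the relative entropy $\mathcal D$,
$$
\mathcal S(\rho)-\mathbb E\,\mathcal S(\rho^Y)=\mathbb E\,\mathcal D\big(\mathcal C(\mathbb P_Y)\,\|\,\mathcal C(\mathbb P)\big)\le\mathbb E\,\mathcal D(\mathbb P_Y\|\mathbb P).
$$
The right side is the mutual information of $s$ and $Y$. This is at most the mean relative entropy of the law of $Y$ given $s$ with respect to the standard Gaussian, which equals $\frac12\mathbb E|f(s)|^2$. ∎

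Call a state *symmetric* if it is invariant under translations, permutations of the coordinate axes, and spin rotations about the third axis. For such a state and a bond $\langle xy\rangle$, define
$$
\alpha=\langle\mathbf S_x\cdot\mathbf S_y\rangle,\qquad z=-2\langle S_x^3S_y^3\rangle,\qquad g_k=\langle(\hat S^1_k)^\dagger\hat S^1_k\rangle .
$$
For $k\ne0$, set
$$
b_k=\nu_k+\frac\tau{\epsilon_k},\qquad\nu_k=\left(\frac{(\alpha-z)_+(1-\gamma_k)+(\alpha+z)_+(1+\gamma_k)}{16(1-\gamma_k)}\right)^{1/2}.\tag{S2}
$$

**Lemma 5.** *Every symmetric state satisfies*
$$
\frac12\sum_{k\ne0}\epsilon_k\big(\sqrt{g_k}-\sqrt{b_k}\big)_+^2\ \le\ \mathcal F(\rho)-F_0.\tag{S3}
$$

*Proof.* Let $u_k\ge0$ be even and invariant under permutations of the axes, with $u_0=0$. Apply Lemma 4 in the joint eigenbasis of *all* the $S_x^1$, with $f(s)\in\mathbb R^\Lambda$ defined by $\hat f_k=\sqrt{u_k}\,\hat s_k$.

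We first compute the mean change in energy. The terms $S^1_xS^1_y$ are diagonal and are unaffected. Write
$$
S^2_xS^2_y=\tfrac12(S^2_xS^2_y+S^3_xS^3_y)+\tfrac12(S^2_xS^2_y-S^3_xS^3_y).
$$
The first part changes $(s_x,s_y)$ by $\pm(1,-1)$ and has expectation $(\alpha-z)/4$. The second changes it by $\pm(1,1)$ and has expectation $(\alpha+z)/4$. The corresponding values of $|f(s)-f(s')|^2$ are $2L^{-d}\sum_ku_k(1-\gamma_k)$ and $2L^{-d}\sum_ku_k(1+\gamma_k)$.

There are $dL^d$ bonds. By Lemma 4(b) and $1-e^{-y}\le y$, the mean energy increases by at most $\frac12\sum_ku_k\epsilon_k\nu_k^2$. Together with Lemma 4(c), this gives
$$
\mathbb E\,\mathcal F(\rho^Y)\le\mathcal F(\rho)+\frac12\sum_ku_k\big(\epsilon_k\nu_k^2+\tau g_k\big).
$$

On the other hand, (S1), Lemma 4(a) and the Cauchy–Schwarz inequality give
$$
\mathbb E\,\mathcal F(\rho^Y)-F_0\ge\frac12\sum_k\epsilon_k\,\mathbb E\big|\mathbb E[\hat s_k|Y]\big|^2\ge\frac12\sum_k\epsilon_k\frac{\big|\mathbb E\,\hat s_k\overline{\hat Y_k}\big|^2}{\mathbb E|\hat Y_k|^2}=\frac12\sum_k\epsilon_k\frac{u_kg_k^2}{1+u_kg_k}.
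$$

Take $u_k=0$ unless $g_k>b_k$. If $g_k>b_k$, then $\nu_k^2+\tau g_k/\epsilon_k\le g_kb_k$. With $y_k=u_kg_k$, the two estimates combine to
$$
\mathcal F(\rho)-F_0\ge\frac12\sum_{k\ne0:\ g_k>b_k}\epsilon_k\Big(\frac{y_kg_k}{1+y_k}-y_kb_k\Big).
$$
The supremum of the bracket over $y_k\ge0$ is $(\sqrt{g_k}-\sqrt{b_k})^2$. The choice of $y_k$ depends only on $(g_k,b_k)$, so it respects the symmetries required of $u$. ∎

We also need a rough version without symmetry. For any state, let $G_k=\sum_{\sigma=1,2}\langle(\hat S^\sigma_k)^\dagger\hat S^\sigma_k\rangle$. Let $0\le\lambda_k\le1$ be invariant under permutations of the axes and vanish for $|k|<\kappa$. Then
$$
L^{-d}\sum_k\lambda_kG_k\ \le\ CL^{-d}\sum_{k\ne0}\lambda_k\Big(\frac1{|k|}+\frac\tau{|k|^2}\Big)+\frac{C\,X(\rho)}{(\kappa L)^2}.\tag{S4}
$$
Indeed, averaging $\rho$ over the symmetries leaves the left side unchanged. It does not increase $\mathcal F$, which is convex and invariant. For a symmetric state, $G_k=2g_k\le4b_k+4(\sqrt{g_k}-\sqrt{b_k})_+^2$, and (S3) gives (S4).

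### Step 2: Order in every macroscopic cube

We use the two integrals evaluated in [8] (see also [21]):
$$
I_d=\int(\gamma_k)_+\sqrt{\frac{1+\gamma_k}{1-\gamma_k}}\,dk,\qquad I_2\approx0.647,\quad I_3\approx0.350 .
$$
We need only $I_2<0.655$ and $I_3<0.355$.

For an integer $\ell$, let $\bar{\mathbf S}_x$ be the average of $\mathbf S_y$ over $y\in x+\{0,\dots,\ell-1\}^d$. Let $\phi_\ell(k)$ be the Fourier multiplier of this average. It is continuous, $|\phi_\ell|\le1=\phi_\ell(0)$, and $\phi_\ell(k)\to0$ as $\ell\to\infty$ for $k\neq0$.

**Lemma 6.** *There is $\tau_0>0$ for which the following holds. Consider a sequence of states with $L\to\infty$ and $\mathcal F(\rho)-F_0=o(L^d)$. Let $Q_L\subset\Lambda$ be cubes of even side with $\liminf|Q_L|/L^d>0$. Then, for every fixed $\ell$,*
$$
\liminf\frac1{|Q_L|}\sum_{x\in Q_L}\big\langle|\bar{\mathbf S}_x|^2\big\rangle\ge m_0^2.\tag{S5}
$$

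*Proof.* We first reduce to $Q_L=\Lambda$. Regard $Q=Q_L$ as a torus, with free energy functional $\mathcal F_Q$ and equilibrium state $\omega_Q$. Let $\rho_Q$ and $\rho_{Q^c}$ be the marginals of $\rho$. Subadditivity of the entropy gives
$$
F_0\le\mathcal F(\omega_Q\otimes\rho_{Q^c})\le\mathcal F(\rho)-\mathcal F_Q(\rho_Q)+\mathcal F_Q(\omega_Q)+CL^{d-1}.
$$
So $\rho_Q$ satisfies the hypothesis on the torus $Q$. Imposing periodicity changes only $O(\ell L^{d-1})$ terms of the sum in (S5). We may therefore assume $Q_L=\Lambda$. By averaging, we may assume that $\rho$ is symmetric. After passing to a subsequence, we may assume that $\alpha$ and $z$ converge, and we use the same letters for their limits.

Following [8], we use the sum rule $\alpha=2L^{-d}\sum_k\gamma_kg_k$. Fix $\kappa>0$. By (S3) and the triangle inequality in $\ell^2$,
$$
\limsup L^{-d}\sum_{|k|\ge\kappa}(\gamma_k)_+\,g_k\le\int(\gamma_k)_+\,b_k\,dk .
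$$
Consequently,
$$
\liminf\,2L^{-d}\sum_{|k|<\kappa}g_k\ \ge\ \alpha-2\int(\gamma_k)_+\,b_k\,dk=:\Theta(\alpha,z,\tau).
$$
The average in (S5) equals $2L^{-d}\sum_k|\phi_\ell(k)|^2g_k$. Letting $\kappa\to0$, we see that its lower limit is at least $\Theta$. It remains to show that $\Theta\ge m_0^2$.

The limiting parameters satisfy
$$
\alpha_0-\frac{\tau\ln2}d\le\alpha\le\alpha_0,\qquad\alpha-\frac z2\le\frac14,\qquad\alpha+\frac z2\le\frac{d+1}{4d}.\tag{S6}
$$
The first bound follows from $F_0\le E_0$ and $0\le\mathcal S\le L^d\ln2$. The second is the inequality $\vec S_x\cdot\vec S_y\le\frac14$ for three-component spins. The third is Anderson's bound $-\vec S_x\cdot\sum_{y\sim x}\vec S_y\le\frac{d+1}2$ [22], applied after rotating the spin at $x$ by $\pi$ about the third axis.

Suppose first that $\tau=0$. Then $\alpha=\alpha_0\ge\frac14$, and (S6) gives $0\le z\le2\alpha/d$. Using $\sqrt{\alpha/2}\le\sqrt2\,\alpha$, we find
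$$
\Theta\ge\alpha_0\Big(1-\sqrt2\int(\gamma_k)_+\sqrt{\frac{1+2\gamma_k/d}{1-\gamma_k}}\,dk\Big).
$$
For $d=2$ the integral is $I_2$, so $\Theta>0.073\,\alpha_0$. For $d=3$, concavity gives
$$
\sqrt{1+2\gamma/3}\le\sqrt{1+\gamma}-\frac{\gamma}{6\sqrt{1+\gamma}}\qquad(\gamma\ge0).
$$
The integral is therefore at most $I_3-\frac16\int(\gamma_k)_+^2\,dk=I_3-\frac1{72}$, so $\Theta>0.517\,\alpha_0$.

In both cases $\Theta$ exceeds $m_0^2$ by a fixed margin. For $d=3$, the function $\Theta$ is continuous in $(\alpha,z,\tau)$, because $1/\epsilon_k$ is integrable. The compact set (S6) decreases to its $\tau=0$ version as $\tau\downarrow0$. Hence $\Theta\ge m_0^2$ on this set for all $\tau\le\tau_0$, if $\tau_0$ is small enough. We also take $\tau_0\le\frac12$. ∎

### Step 3: The free energy barrier

From now on, $|s\rangle$ is the sublattice basis of the main text. The field $M$ takes values in a real Euclidean space of dimension $D=2(2K+1)^d$.

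For $v\in\mathbb Z^d$, put $H_v=B_v^\dagger HB_v$ and
$$
X_v(\rho)=X(B_v\rho B_v^\dagger)=L^{2-d}\big(\operatorname{Tr}\rho H_v-\tau\mathcal S(\rho)-F_0\big)\ge0 .
$$
We have $B_v^\dagger a_xB_v=\chi_v(x/L)\,a_x$, so $H_v$ is again a sum of bounded bond terms. Each term changes at most two entries of $s$. Therefore
$$
\sum_{s'}|(H_v)_{ss'}|\le CL^d,\qquad\|M(s)-M(s')\|\le C\sqrt D\,L^{-d}\ \ \text{ if }(H_v)_{ss'}\ne0.\tag{S7}
$$
The identity $1+e^{2i\theta}=2e^{i\theta}\cos\theta$ gives $\|H+H_{2v}-2H_v\|\le C|v|^2L^{d-2}$. Since $X_{2v}\ge0$, it follows that
$$
X(\rho)\le2X_v(\rho)+C|v|^2.\tag{S8}
$$

**Proposition 7.** *Let $v\in\mathbb Z^d$ and $\eta>0$. Let $\Phi$ be a bounded Lipschitz function on $L^2(\mathbb T^d;\mathbb C)$ with $\Phi(m)\le\mathcal I(\chi_vm)$ for all $m$. Then, for every sufficiently large $K$, all $L\ge L_0(K)$, and all states $\rho$,*
$$
X_v(\rho)\ge\operatorname{Tr}\rho\,\Phi(M)-\eta.\tag{S9}
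$$

*Proof.* Suppose not. Then (S9) fails along a sequence $(K,L,\rho)$ with $K\to\infty$ and $L\ge e^K$. All limits below are taken along this sequence or a subsequence. Note that $D\le C(\ln L)^d$.

*Making the field sharp.* Apply Lemma 4 with $f=L^{1/4}M$. Let $m^y$ be the mean of $M$ in the state $\rho^y$, and let $\Sigma^y=\operatorname{Tr}\rho^y\|M-m^y\|^2$. The conditional mean is the best estimator, so
$$
\mathbb E\,\Sigma^Y\le\mathbb E\|M-L^{-1/4}Y\|^2=DL^{-1/2}.
$$
By Lemma 4(b), (S7) and the Schur test, the mean of $H_v$ changes by at most $CDL^{1/2-d}$. By Lemma 4(c), the entropy term increases by at most $\tau L^{1/2}$ on average. Both quantities are $o(L^{d-2})$ in our regimes. Since $\Phi$ is Lipschitz,
$$
\mathbb E\big[X_v(\rho^Y)-\Phi(m^Y)+L^{1/4}\Sigma^Y\big]\le-\eta+o(1).
$$
Choose an outcome $y$ for which the bracket is at most $-\eta/2$. Rename $\rho^y$ as $\rho$ and $m^y$ as $m_L$. Since $\Phi$ is bounded and $X_v\ge0$, we obtain, using (S8),
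$$
X_v(\rho)\le\Phi(m_L)-\frac\eta2,\qquad X(\rho)=O(1),\qquad\operatorname{Tr}\rho\,\|M-m_L\|^2\to0.\tag{S10}
$$

*Removing the sublattices.* For a lattice field $\mathbf A_x=(A^1_x,A^2_x)$ of self-adjoint operators, define the seminorm
$$
[\mathbf A]^2=L^{-d}\sum_x\big\langle(A^1_x)^2+(A^2_x)^2\big\rangle_\rho .
$$
We identify a complex field with its real and imaginary parts, and we evaluate trigonometric polynomials at $x/L$.

Let $\mathbf N$ be the part of $\mathbf S$ with momenta in $\mathcal K=\{2\pi q/L:|q|_\infty\le K\}$. The indicator functions of the two sublattices are $\frac12(1\pm e^{i\boldsymbol\pi\cdot x})$, where $\boldsymbol\pi=(\pi,\dots,\pi)$. By Parseval's identity and (S4),
$$
[M-\mathbf N]^2=L^{-d}\sum_{k\in\mathcal K}G_{k+\boldsymbol\pi}\to0 .
$$
Together with (S10), this gives
$$
[\mathbf N-m_L]\to0.\tag{S11}
$$

*The gradient energy.* Let $f_L$ be the trigonometric polynomial $\langle N^1+iN^2\rangle_\rho$. It is the low-momentum part of $\langle a_x\rangle_\rho$, and $\|f_L-m_L\|\to0$ by (S11).

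Apply (S1) to $B_v\rho B_v^\dagger$, whose mean field is $\chi_v(x/L)\langle a_x\rangle_\rho$, and discard the remaining momenta. Since $\epsilon_k/|k|^2\to1$ as $k\to0$, we get
$$
X_v(\rho)\ge\big(\tfrac12-o(1)\big)\|\nabla(\chi_vf_L)\|^2 .
$$
By Rellich's theorem and weak lower semicontinuity, a subsequence of $m_L$ converges in $L^2$ to some $m\in H^1$, with
$$
\|m\|\le1,\qquad\tfrac12\|\nabla(\chi_vm)\|^2\le\Phi(m)-\frac\eta2.\tag{S12}
$$

*The modulus.* Fix $\ell$. We have
$$
[\bar{\mathbf S}-\mathbf N]^2=L^{-d}\sum_{k\in\mathcal K}|1-\phi_\ell(k)|^2G_k+L^{-d}\sum_{k\notin\mathcal K}|\phi_\ell(k)|^2G_k .
$$
The first sum tends to zero, since $L^{-d}\sum_kG_k=\frac12$ and $K/L\to0$. To the second we apply (S4) with $\kappa=2\pi K/L$. The last term of (S4) is then $O(K^{-2})$. Hence
$$
\limsup\,[\bar{\mathbf S}-\mathbf N]^2\le C\int|\phi_\ell(k)|^2\Big(\frac1{|k|}+\frac\tau{|k|^2}\Big)dk=:\varepsilon_\ell^2 .
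$$
The weight is integrable in both regimes, so $\varepsilon_\ell\to0$ as $\ell\to\infty$ by dominated convergence.

Let $Q\subset\mathbb T^d$ be a cube, and let $Q_L$ be lattice cubes of even side that approximate $LQ$ up to a boundary layer of bounded width. By Lemma 6, (S11) and the triangle inequality,
$$
\liminf\Big(L^{-d}\sum_{x\in Q_L}|m_L(x/L)|^2\Big)^{1/2}\ge m_0|Q|^{1/2}-\varepsilon_\ell .
$$
The polynomial $m_L$ and its gradient are uniformly $O((\ln L)^3)$. The Riemann sum therefore differs from $\int_Q|m_L|^2$ by $o(1)$. Letting $\ell\to\infty$ gives $\int_Q|m|^2\ge m_0^2|Q|$ for every cube $Q$. By Lebesgue's differentiation theorem, $|m|\ge m_0$ almost everywhere.

Now (S12) says that $\mathcal I(\chi_vm)<\Phi(m)$, contrary to the hypothesis. ∎

Fix $R\ge10$, and define
$$
r(m)=\operatorname{dist}\Big(m,\bigcup_w\mathcal M_w\Big),\qquad\Phi_0(m)=R\min\{1,r(m)/\delta\}.
$$
If $\mathcal I(m)\le R$, then $r(m)=0$. Hence $\Phi_0\le\mathcal I$. We fix any $K$ for which Proposition 7 applies with $v=0$ and $\eta=1$. For large $L$, it gives
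$$
X(\rho)\ge\operatorname{Tr}\rho\,\Phi_0(M)-1\qquad\text{for all states }\rho.\tag{S13}
$$

### Step 4: Exponential tilting

Define the projections onto the barrier region and onto the wells by
$$
Z=\mathbf 1\big(r(M)\ge2\delta\big),\qquad Z_0=\mathbf 1\big(r(M)<\delta\big).
$$
The next lemma is the counterpart of the bound on the deformed Hamiltonian in [16].

**Lemma 8.** *Let $\Psi$ be a real $1$-Lipschitz function on $L^2(\mathbb T^d;\mathbb C)$, and let $T=e^{\mu\Psi(M)}$ with $0\le\mu\le L^d/\sqrt D$. Then*
$$
\|\operatorname{Re}(THT^{-1})-H\|\le CD\mu^2L^{-d}.
$$

*Proof.* The operator inside the norm has the matrix elements
$$
H_{ss'}\Big(\cosh\big[\mu\Psi(M(s))-\mu\Psi(M(s'))\big]-1\Big).
$$
Apply (S7) and the Schur test. ∎

**Lemma 9.** *In regime (i), there is $c_1>0$ such that $\|Z\Pi\|\le R\,e^{-c_1\delta L^{d-1}}$ for large $L$.*

*Proof.* Set $E=E_0+(R-3)L^{d-2}$ and
$$
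H'=H-E+RL^{d-2}Z_0 .
$$
At $\tau=0$, (S13) is the operator inequality $H-E_0\ge L^{d-2}(\Phi_0(M)-1)$. Since $\Phi_0(M)+RZ_0\ge R$, it implies $H'\ge2L^{d-2}$.

Let $T=e^{\mu r(M)}$ with $\mu=c_1L^{d-1}$. Choose $c_1>0$, depending only on $D$ and $d$, so that the error in Lemma 8 is at most $L^{d-2}$. As $T$ commutes with $Z_0$, we get $\operatorname{Re}(TH'T^{-1})\ge L^{d-2}$. Grönwall's lemma gives $\|Te^{-\sigma H'}T^{-1}\|\le e^{-\sigma L^{d-2}}$ for $\sigma\ge0$. Moreover, $\|ZT^{-1}\|\le e^{-2\mu\delta}$ and $\|TZ_0\|\le e^{\mu\delta}$. Inequality (7) now yields
$$
\|Ze^{-\sigma H'}Z_0\|\le e^{-\mu\delta}e^{-\sigma L^{d-2}}.\tag{S14}
$$

We have $\|e^{\sigma(H-E)}\Pi\|\le1$, so $e^{-\sigma H'}e^{\sigma(H-E)}\Pi\to0$ as $\sigma\to\infty$. Integrating the derivative of this expression gives
$$
\Pi=RL^{d-2}\int_0^\infty e^{-\sigma H'}Z_0\,e^{\sigma(H-E)}\Pi\,d\sigma .
$$
Multiply by $Z$ on the left and use (S14). ∎

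**Lemma 10.** *In regime (ii), $\operatorname{Tr}\omega Z\le2e^{-(R-1)L/\tau}$ for large $L$.*

*Proof.* Let $\beta=1/\tau$ and $W=\beta L\,\Phi_0(M)$. We spread the tilt $e^W$ over the imaginary-time interval. The operator $U(\sigma)=e^{\sigma W}e^{-\sigma\beta H}$ solves
$$
U'(\sigma)=A(\sigma)U(\sigma),\qquad A(\sigma)=W-\beta e^{\sigma W}He^{-\sigma W}.
$$
Apply Lemma 8 with $\Psi=\delta\Phi_0/R$ and $\mu=\sigma\beta RL/\delta$. The error is $O(1/L)$. Hence $\operatorname{Re}A(\sigma)\le W-\beta H+\ln2$ for $0\le\sigma\le1$ and large $L$.

The operator $U(1)$ is the limit, as $N\to\infty$, of the ordered product of the $N$ factors $e^{A(j/N)/N}$. Every matrix satisfies $\|e^A\|_N\le\|e^{\operatorname{Re}A}\|_N$ in the Schatten norms [23, Theorem IX.3.1]. Hölder's inequality therefore gives
$$
\operatorname{Tr}e^We^{-\beta H}\le\sup_{0\le\sigma\le1}\operatorname{Tr}e^{\operatorname{Re}A(\sigma)}\le2\operatorname{Tr}e^{W-\beta H}.
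$$
By the Gibbs variational principle and (S13),
$$
\ln\operatorname{Tr}e^{W-\beta H}=\max_\rho\big(\operatorname{Tr}\rho W-\beta\mathcal F(\rho)\big)\le-\beta F_0+\beta L .
$$
Thus $\operatorname{Tr}\omega e^W\le2e^{\beta L}$. The claim follows from $Z\le e^{W-\beta RL}$. ∎

### Step 5: Conclusion

*Proof of Theorem 2.* Suppose that $[H,P_w]_{ss'}\ne0$. Then $H_{ss'}\neq0$, and the distances of $M(s)$ and $M(s')$ from $\mathcal M_w$ lie on opposite sides of $3\delta$. By (S7), both lie in $(2\delta,4\delta)$ when $L$ is large. By Lemma 3(c), both fields are at distance at least $6\delta$ from every other $\mathcal M_{w'}$. Hence
$$
[H,P_w]=[H,P_w]Z.
$$
We also have $1-P\le Z$ and $\|[H,P_w]\|\le CL^d$. Both $\Pi$ and $\omega$ commute with $H$, so integrating $\frac d{dt}P_w(t)$ gives
$$
\|(P_w(t)-P_w)\Pi\|\le CL^d|t|\,\|Z\Pi\|,\qquad\|(P_w(t)-P_w)\omega^{1/2}\|_2\le CL^d|t|\,(\operatorname{Tr}\omega Z)^{1/2}.
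$$
Here $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Parts (a) and (b) follow from Lemmas 9 and 10, with $c=c_1\delta/3$.

Next, let $\Delta=P_w(t)-P_w$, so that $\|\Delta\|\le1$. We claim that, for large $L$, every state $\rho$ satisfies
$$
|\operatorname{Tr}\rho\Delta|^2\le\operatorname{Tr}\rho\Delta^2\le\frac{3X(\rho)+1}R\qquad\text{for }|t|\le t_L.\tag{S15}
$$
In regime (i), Markov's inequality gives $\operatorname{Tr}\rho(1-\Pi)\le X(\rho)/(R-3)$. The claim follows from part (a) and $\operatorname{Tr}\rho\Delta^2\le2\|\Delta\Pi\|^2+2\operatorname{Tr}\rho(1-\Pi)$.

In regime (ii), part (b) gives $\operatorname{Tr}\omega\Delta^2\le e^{-RL/(2\tau)}$. Monotonicity of the relative entropy under the measurement $\{\Delta^2,1-\Delta^2\}$ then yields
$$
\frac{RL}{2\tau}\operatorname{Tr}\rho\Delta^2-\ln2\le\mathcal D(\rho\|\omega)=\frac{L\,X(\rho)}\tau ,
$$
which implies (S15).

We turn to (c). Let $\alpha_L=\operatorname{Tr}\omega\,a_x^\dagger a_{x+e_j}$. By symmetry it is real and independent of the bond, and $0\le\alpha_L\le\frac12$. With $\theta_j=2\pi w_j/L$,
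$$
X(\rho_t)=X(\rho_0)=\alpha_LL^2\sum_j(1-\cos\theta_j)\le2\pi^2|w|^2\alpha_L.\tag{S16}
$$
For $R$ sufficiently large, (S15) therefore gives $|\operatorname{Tr}\rho_tP_w-\operatorname{Tr}\rho_0P_w|\le\varepsilon/2$ for $|t|\le t_L$.

It remains to identify the initial circulation. Take $R\ge2m_0^2+4\pi^2|w|^2$, and set
$$
\Phi_1(m)=m_0^2\min\{1,\operatorname{dist}(m,\mathcal M_w)/\delta\}.
$$
If $\mathcal I(\chi_{-w}m)<m_0^2$, then Lemma 3(a,b) shows that $\deg m=w$ and $\mathcal I(m)\le R$, so $\Phi_1(m)=0$. Hence $\Phi_1(m)\le\mathcal I(\chi_{-w}m)$ for all $m$.

Apply Proposition 7 with $v=-w$ and $\eta=m_0^2\varepsilon/2$. Since $X_{-w}(\rho_0)=X(\omega)=0$, it gives
$$
m_0^2\operatorname{Tr}\rho_0(1-P_w)\le\operatorname{Tr}\rho_0\Phi_1(M)\le m_0^2\varepsilon/2
$$
for all sufficiently large $K$ and then $L$. This proves (c). ∎

*Proof of Theorem 1.* We boost $\rho_t$ a second time. The result has circulation $2w$, and its free energy is too large to be accounted for unless $\rho_t$ still carries a current.

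Let $\Gamma=8\pi^2m_0^2|w|^2$. Choose $R\ge\max\{2\Gamma+4\pi^2|w|^2,\ 8\tau A\}$ large enough for Theorem 2(c) to hold with $\varepsilon=0.002$. Define
$$
\Phi_2(m)=\Gamma\min\Big\{1,\big(4-\operatorname{dist}(m,\mathcal M_w)/\delta\big)_+\Big\}.
$$
We check that $\Phi_2(m)\le\mathcal I(\chi_wm)$. Otherwise, $\operatorname{dist}(m,\mathcal M_w)<4\delta$ and $\mathcal I(\chi_wm)<\Gamma$. Lemma 3(b) gives $\mathcal I(m)\le R$, and Lemma 3(c) then gives $\deg m=w$. So $\deg(\chi_wm)=2w$, and Lemma 3(a) gives $\mathcal I(\chi_wm)\ge\Gamma$, a contradiction.

We have $\Phi_2(M)\ge\Gamma P_w$. Apply Proposition 7 with $v=w$ and $\eta=0.001\,\Gamma$, together with Theorem 2(c). For a sufficiently large fixed $K$ and all large $L$,
$$
X_w(\rho_t)\ge0.997\,\Gamma\qquad\text{for }|t|\le t_L.\tag{S17}
$$

Let $\theta=2\pi n/L$. Because the flow is diagonal, $H_w=\cos\theta\,H+\sin\theta\,J$. Energy conservation gives $\operatorname{Tr}\rho_tH=-3\alpha_LL^3\cos\theta$. Using (S16), we find
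$$
\begin{aligned}
X_w(\rho_t)&=X(\rho_t)+3\alpha_LL^2\cos\theta\,(1-\cos\theta)+\frac{\sin\theta}L\operatorname{Tr}\rho_tJ\\
&\le4\pi^2|w|^2\alpha_L+\frac{\sin\theta}L\operatorname{Tr}\rho_tJ .
\end{aligned}
$$
Now insert (S17), $m_0^2=0.515\,\alpha_0$ and $\alpha_L\le\alpha_0+o(1)$. For $|t|\le t_L$ and large $L$,
$$
\frac{\sin\theta}L\operatorname{Tr}\rho_tJ\ \ge\ 4\pi^2|w|^2\alpha_0\big(0.997\cdot1.03-1-o(1)\big)\ \ge\ 0.025\cdot4\pi^2|w|^2\alpha_0 .
$$

At time zero, $\operatorname{Tr}\rho_0J=3\alpha_LL^3\sin\theta$. This is positive for large $L$, by the first bound in (S6). It satisfies
$$
\frac{\sin\theta}L\operatorname{Tr}\rho_0J\le4\pi^2|w|^2\big(\alpha_0+o(1)\big).
$$
The last two displays give the inequality in (5) for $|t|\le t_L$. Finally, $t_L=e^{cL^2}$ for $\tau=0$, and $t_L\ge e^{AL}$ for $\tau>0$. ∎

We close with the remark on impurities. Let $H_{\rm imp}=H+\sum_xv_xn_x$ with real $v_x$ and $\sum_x|v_x|\le\Upsilon L^{d-2}$, where $\Upsilon$ is fixed. In regime (i), (S13) gives $H_{\rm imp}-E_0\ge L^{d-2}(\Phi_0(M)-1-\Upsilon)$, and (S7) holds for $H_{\rm imp}$ when $L$ is large. The proof of Theorem 2(a) uses no other property of the Hamiltonian. That statement therefore holds for the dynamics of $H_{\rm imp}$, with $\Pi=\mathbf 1\big(H_{\rm imp}\le E_0+(R-3-\Upsilon)L^{d-2}\big)$.
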